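\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dual}{Dual}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\capa}{cap}

\title{Exact Minimum Cost Flow in $n^{2/3+o(1)}D^{1/3}$ CONGEST Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

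\begin{document}
\maketitle

\begin{abstract}
We study exact minimum cost flow in the CONGEST model, on directed networks with $n$ nodes, hop diameter $D$, and polynomially bounded integer costs and capacities. We give a randomized algorithm that takes $n^{2/3+o(1)}D^{1/3}$ rounds, whatever the number of edges. The best published bound, $n^{1/2+o(1)}(\sqrt n+D)$~\cite{Vos23}, is never below $n$. Ours is $n^{2/3+o(1)}$ on networks of small diameter, and it is sublinear whenever $D\le n^{1-\Omega(1)}$. The same bound follows for maximum flow, minimum $s$-$t$ cut, and maximum weight bipartite matching. The algorithm uses no interior point method and solves no Laplacian system. It is a primal-dual first-order method in which most steps involve only neighbors, and in which long-range information travels as individual sampled messages. Its preconditioner is rebuilt from near-optimal solutions by a cut-matching game.
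\end{abstract}

\section{Introduction}

In the CONGEST model~\cite{Pel00}, the $n$ nodes of a network proceed in synchronous rounds, and in each round every link carries $O(\log n)$ bits in each direction. Many global problems require $\tilde\Omega(\sqrt n+D)$ rounds~\cite{DHK12}, where $D$ is the hop diameter of the underlying undirected network. For spanning trees~\cite{KP98}, approximate undirected maximum flow~\cite{GKK18}, and even shortest paths with negative weights~\cite{ABC24}, this bound is matched up to $n^{o(1)}$ factors when $D$ is small. Exact flow has remained far behind: no published algorithm is sublinear in $n$ for general capacities, even when $D=O(\log n)$.

The existing exact algorithms~\cite{FGL21,Vos23} follow the \emph{Laplacian paradigm}. The faster one, by de Vos~\cite{Vos23}, runs the $\tilde O(\sqrt n)$ iterations of the interior point method of Lee and Sidford~\cite{LS14}. Each iteration solves Laplacian systems in $n^{o(1)}(\sqrt n+D)$ rounds. The second factor is almost optimal~\cite{FGL21}, and lowering the first is a long-standing problem in optimization. We avoid multiplying the two. Our method makes more than $\sqrt n$ iterations, but each needs only communication between neighbors, or the broadcast of a few messages.

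\subsection{Our Results}

\begin{theorem}\label{thm:flow}
Let $G$ be a directed network with integer capacities and costs of absolute value $\poly(n)$. With high probability, an integral minimum cost maximum $s$-$t$ flow, or an integral minimum cost circulation, can be computed in $n^{2/3+o(1)}D^{1/3}$ rounds of the CONGEST model.
\end{theorem}

As usual, each node knows the data of its incident arcs and outputs the flow on them. For every $D$, Theorem~\ref{thm:flow} improves the general bound of~\cite{Vos23} by a factor of at least $n^{1/6-o(1)}$. For $D=n^{o(1)}$ the factor is $n^{1/3-o(1)}$. We do not reach the lower bound $\tilde\Omega(\sqrt n+D)$: at small diameter, the exponent now lies between $1/2$ and $2/3$.

\begin{corollary}\label{cor}
For polynomially bounded integer weights, a directed minimum $s$-$t$ cut and a maximum weight bipartite matching can be computed with high probability in $n^{2/3+o(1)}D^{1/3}$ rounds.
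\end{corollary}

The proof is organized around a preconditioner that we call a \emph{chart} (Definition~\ref{def:chart}). Its \emph{width} $W$ bounds the current duality gap, and its \emph{quality} $q$ plays the role of a condition number. The main technical result is the following solver.

\begin{theorem}\label{thm:solver}
Suppose we are given a polynomially bounded circulation instance, a chart of width $W$ and quality $q=n^{o(1)}$, and $\epsilon=n^{-o(1)}$. With high probability, we can compute a feasible circulation and a dual solution with duality gap at most $\epsilon W$ in $n^{2/3+o(1)}D^{1/3}$ rounds.
\end{theorem}

We then show that polylogarithmically many calls to this solver produce a chart of at most half the width, whose quality does not depend on the old one (Theorem~\ref{thm:refine}).

\subsection{Related Work}

\paragraph{Distributed Flows and Matchings}
Forster et al.~\cite{FGL21} solve unit capacity minimum cost flow in $m^{3/7+o(1)}(\sqrt nD^{1/4}+D)$ rounds on networks with $m$ edges. On planar, excluded-minor, and expander networks, the algorithm of~\cite{Vos23} takes $n^{1/2+o(1)}D$ rounds, which is better than ours on these classes when $D$ is below $n^{1/4}$. Planar maximum $s$-$t$ flow has still faster algorithms~\cite{ADPW25,Sen26}. Unweighted maximum matching takes $\tilde O(n)$ rounds~\cite{AKO18,IKY24}.

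\paragraph{Continuous and Combinatorial Methods}
Sequentially, minimum cost flow takes almost linear time~\cite{CKL22}. Interior point methods also give $\tilde O(\sqrt n)$ parallel depth~\cite{BGJV25} and streaming passes~\cite{BSW26}. Haeupler, Jiang, and Saranurak~\cite{HJS26} give a combinatorial algorithm, through a different reduction from exact to approximate primal-dual solutions.

We use several known ideas. Preconditioned first-order methods for undirected flows appear in Sherman's work~\cite{She13}, and Peng~\cite{Pen16} lets such a solver build its own preconditioner. The trade-off between remaining flow and potential range is familiar from scaling algorithms~\cite{GT89,GR98}. Our inner loop combines optimistic mirror descent~\cite{Nem04,RS13} with variance reduction around snapshots~\cite{CJST19,AM22}. Treating small pieces locally and large ones over a BFS tree goes back to spanning tree algorithms~\cite{KP98}. Section~\ref{sec:refine} adapts the cut-matching game~\cite{KRV09}, with the entropy potential of~\cite{KKOV07}.

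\paragraph{Distributed Congestion Approximators}
The only substantial external result in our proof concerns undirected graphs. For capacities $F$ and $U\subseteq V$, let $F(\partial U)$ be the capacity of the cut around $U$. For an edge $t$ of a rooted tree, let $V_t$ be the set of vertices below it.

\begin{theorem}[Ghaffari et al.~\cite{GKK18}]\label{thm:GKK}
There is $\alpha=n^{o(1)}$ such that the following can be done with high probability in any connected undirected network with polynomially bounded capacities $F$.
\begin{enumerate}[(a)]
\item A $(1-\epsilon)$-approximate maximum $s$-$t$ flow is computed in $n^{o(1)}(\sqrt n+D)/\epsilon^{3}$ rounds.
\item In $n^{o(1)}(\sqrt n+D)$ rounds, $O(\log n)$ rooted virtual trees on $V$ are computed, with capacities $\capa(t)\ge F(\partial V_t)$. Every demand $b$ can be routed in the network with congestion at most $\alpha\max_t|b(V_t)|/\capa(t)$, where $t$ ranges over the edges of all trees. A convergecast or downcast on these trees takes $n^{o(1)}(\sqrt n+D)$ rounds.\footnote{A convergecast gives every vertex the sum or the maximum over its subtree, and a downcast gives it the sum over its ancestors. In~\cite{GKK18} the convergecast is applied to sums. It only merges partial results, so it computes maxima in the same way.}
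\end{enumerate}
\end{theorem}

\section{Overview and Techniques}

\subsection{The Solver}
A chart provides capacities $F$ and lengths $S$. Normalize $W=1$. Violations of flow conservation that can be routed within a small fraction of $F$ are cheap to repair. Near-optimal flows are within $S$-weighted $\ell_1$-distance $O(1)$ of the current flow. Finally, vertices that are close with respect to $S$ are well connected with respect to $F$.

We first split the problem into $O(\log n)$ \emph{scales} (Section~\ref{sec:solver}). At scale $Y$, potentials have to move by at most $Y$, and the flow has to change along simple paths of total value $X=O(1/Y)$.

To solve one scale (Section~\ref{sec:scale}), we expand potentials in a multiresolution family of bump functions. About $n/\ell$ bumps cover more than $\ell$ vertices. Their coefficients are \emph{global} variables, of which every node keeps a copy. All smaller bumps together are replaced by one \emph{local} variable per vertex. This makes the conditioning worse, but a simple path cannot stay in a small bump for more than $\ell$ steps. Together with $XY=O(1)$, this shows that about $\sqrt{n\ell}$ local steps suffice.

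The global variables need about $n/\ell$ steps, and computing their whole gradient in each would cost $(n/\ell)^2$ messages. We send one sampled message per step instead. To pay for the variance, every global variable pulls the flow towards its own snapshot, with a strength that grows with the size of that variable. The total is about $\sqrt{n\ell}+Dn/\ell$ rounds, and we take $\ell=n^{1/3}D^{2/3}$.

\subsection{Minimum Cost Flow}
Any two near-optimal flows certify capacities, namely their difference. Likewise, two near-optimal potentials certify lengths. To obtain enough of both, we solve \emph{probes}: two copies of the instance, with a reward for moving flow between the copies (Section~\ref{sec:refine}). Given two sets of vertices, a probe finds either capacity between them or lengths that separate them. This is the oracle needed in a cut-matching game, and the game yields the next chart. Once the width is at most $1$, rounding gives the exact optimum (Appendix~\ref{app:flow}).

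\section{A Distributed Primal-Dual Solver}\label{sec:solver}

In this section, we derive Theorem~\ref{thm:solver} from a subroutine for one scale.

\paragraph{Definitions and Set-Up}
An instance is a directed graph $(V,E)$ with capacities $u>0$ and costs $c$. Let $\dv f(v)$ be the inflow minus the outflow at $v$. For a potential $h\in\R^V$ and $e=(v,w)$, let $\nabla h_e=h_w-h_v$, so that $\ip{\nabla h}{f}=\ip{h}{\dv f}$. A \emph{circulation} has $\dv f=0$, and $\OPT$ is the minimum cost of a circulation with $0\le f\le u$. Put
\[ L(f,h)=\ip cf-\ip h{\dv f},\qquad \Dual(h)=\min_{0\le f\le u}L(f,h).\]
By LP duality, $\max_h\Dual(h)=\OPT$. The \emph{gap} of a feasible circulation $f$ and a potential $h$ is $\ip cf-\Dual(h)$. We write $\|x\|_S=\sum_eS_e|x_e|$ for flows and $\|h\|_F=\sum_eF_e|\nabla h_e|$ for potentials.

We often use \emph{flow decomposition}. Every $x\in\R^E$ equals $p+z$, where $z$ is a circulation and $p$ is a sum of flows on simple paths of total value $\frac12\|\dv x\|_1$. Paths may use arcs backwards, and all summands agree in sign with $x$ on every arc.

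\begin{definition}\label{def:chart}
A \emph{chart} of width $W$ and quality $q$ consists of a circulation $f^\circ$, a potential $h^\circ$, capacities $F\in\R^E_{>0}$, and an injective map $\Phi$ from $V$ to a real space of dimension at most $q$. Put $S_e=\|\Phi_v-\Phi_w\|_1$ for $e=(v,w)$, and $\cB=\{x:0\le f^\circ+x\le u\}$. We require:
\begin{enumerate}[label=(C\arabic*)]
\item If $|g|\le F$, then $g\in\cB$ and $\ip{c-\nabla h^\circ}{g}\le W$.
\item If $x\in\cB$, then $\ip{c-\nabla h^\circ}{x}\ge\|x\|_S-W$.
\item For every $h\in\R^V$ there is $\mu\in\R^V_{\ge0}$ with $\sum_v\mu_v\le qn\|h\|_F/W$ and
\[|h_v-h_w|\le\|\Phi_v-\Phi_w\|_\infty(\mu_v+\mu_w)\qquad\text{for all }v,w\in V.\]
\end{enumerate}
\end{definition}

Condition (C3) says that $\mu$ is a gradient of $h$ in the sense of Haj{\l}asz~\cite{Haj96}. Each node stores its own part of the chart. \emph{Polynomially bounded} means that all data are at most $\poly(n)$, and that $u_e$, $F_e$, $W$, and the distances between the points $\Phi_v$ are at least $1/\poly(n)$.

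We may add $O(n)$ virtual vertices, simulated by real nodes, as long as each link carries $O(1)$ arcs and the diameter stays $O(D)$. In particular, a super source or super sink is simulated by a copy of a BFS tree with very large capacities.

A quantity is \emph{negligible} if it is at most $n^{-C}$, for a constant $C$ that we may choose as large as we like. Both endpoints of an arc compute its flow by the same rule, so flow values need not be sent. Other real numbers are rounded with negligible error before they are sent. Our error bounds are sums of polynomially many inequalities about the actual iterates, and rounding adds a negligible amount to each. We omit these terms.

In Sections~\ref{sec:solver} and~\ref{sec:scale}, $\kappa$ denotes a known factor $\poly(q)\,n^{o(1)}$. It may grow between occurrences, but never depends on the accuracy parameters $\epsilon,\delta,\tau$. We also normalize: we use $x=f-f^\circ\in\cB$ as the variable, and replace $c$ by $(c-\nabla h^\circ)/W$ and $\Phi$ by $\Phi/W$. Now $W=1$, and (C1) and (C2) give
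\begin{equation}\label{eq:basic}
-1\le\Dual(0)\le\OPT\le0,\qquad \Dual(h)\le1-\|h\|_F.
\end{equation}

\paragraph{Repairing Flows and Potentials}
The next two subroutines each take $n^{o(1)}(\sqrt n+D)$ rounds.

\begin{lemma}\label{lm:route}
Given capacities $F'$ and $r\in\R^V$ with $\sum_vr_v=0$, we can find $g$ with $|g|\le\kappa F'$ such that $\|r+\dv g\|_1$ exceeds $R:=\min_{|g^*|\le F'}\|r+\dv g^*\|_1$ by at most a negligible amount.
\end{lemma}
\begin{proof}
Start with $g=0$. In iteration $i=0,1,\dots$, let $r'=r+\dv g$. Consider the undirected flow problem with capacities $2^iF'$ in which $v$ may send $r'_v$ if $r'_v>0$, and may absorb $-r'_v$ otherwise. Add a $(1-1/\log n)$-approximate maximum flow to $g$.

Before iteration $i$ we have $|g|\le(2^i-1)F'$, so $g^*-g$ respects the capacities. Hence $r'(U)-2^iF'(\partial U)\le R/2$ for all $U$. The cut with source side $U$ has capacity $2^iF'(\partial U)+\frac12\|r'\|_1-r'(U)\ge\frac12(\|r'\|_1-R)$. Each unit of flow lowers $\|r'\|_1$ by two, so the positive part of $\|r'\|_1-R$ shrinks by a factor $\log n$. After $O(\log n/\log\log n)$ iterations it is negligible, and $2^i=n^{o(1)}$.
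\end{proof}

\begin{lemma}\label{lm:flatten}
Given $h$ and $Y$, we can find $h^0$ with $\|h^0-h\|_\infty\le5Y$ such that $\|h^0\|_F\le2\alpha\|h^1\|_F$ for every $h^1$ with $\|h^1-h\|_\infty\le Y$.
\end{lemma}
\begin{proof}
Let $\lambda_v=\lfloor(h_v-Y)/4Y\rfloor$. We choose $h^0=4Y(\lambda+b)$ with $b\in\{0,1\}^V$, which ensures the first bound. For $\theta$ uniform in $[0,\frac12]$, the potential $4Y\lfloor h^1/4Y+\theta\rfloor$ has this form, and its expected $F$-norm is at most $2\|h^1\|_F$.

It remains to minimize $\|\lambda+b\|_F$ within a factor $\alpha$. An edge with $\lambda_v=\lambda_w$ contributes $F_e|b_v-b_w|$. An edge with $\lambda_v>\lambda_w$ contributes $F_e\big((\lambda_v-\lambda_w-1)+b_v+(1-b_w)\big)$. So the objective is a nonnegative constant plus the capacity of an undirected $s$-$t$ cut. Apply Theorem~\ref{thm:GKK}(b) to a unit demand between $s$ and $t$. The tree edge of least capacity that separates them gives an $\alpha$-approximate minimum cut.
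\end{proof}

\paragraph{Algorithm}
At scale $Y$, put $X=10/Y$. A flow is \emph{small} if it is a sum of flows on simple paths, of total value at most $X$, that use no arc in both directions. We prove the following lemma in Section~\ref{sec:scale}.

\begin{lemma}\label{lm:scale}
Let $x^0\in\cB$, $h^0$, and $Y$ be polynomially bounded, with $Y\|\dv x^0\|_1\le10$. Suppose that some $h^1$ satisfies
\[\|h^1-h^0\|_\infty\le Y,\qquad\|h^1-h^0\|_F\le10\alpha,\qquad\Dual(h^1)\ge L(x^0,h^0)-10.\]
For $\delta=n^{-o(1)}$, the algorithm \textsc{SolveScale}$(x^0,h^0,Y,\delta)$ takes $n^{2/3+o(1)}D^{1/3}$ rounds. With high probability, it returns $\bar x\in\cB$ and $\bar h$ such that
\[L(\bar x,h)\le\min\big\{L(x,\bar h),\ L(x,h^0)+Y\|\dv x\|_1\big\}+\delta\big(1+\|x-x^0\|_S+\|h-h^0\|_F\big)\]
for all $x\in\cB$ with $x-x^0$ small and all $h$ with $\|h-h^0\|_\infty\le Y$.
\end{lemma}

We find the circulation by going through the scales upwards, and then the potential by going through them downwards. Choose $\delta=n^{-o(1)}$ small enough that all accumulated errors below are at most $1$.

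\begin{lemma}\label{lm:primal}
With $O(\log n)$ calls to Lemmas~\ref{lm:route} and~\ref{lm:scale}, we can find a circulation $\tilde x\in\cB$ of cost at most $\OPT+\kappa\delta$.
\end{lemma}
\begin{proof}
Let $\Pi_Y(x)=\ip cx+Y\|\dv x\|_1$, and let $\OPT_Y\in[-1,\OPT]$ be its minimum on $\cB$. For negligible $Y$, minimizing $\ip cx$ arc by arc is optimal up to $\delta$. We show how to pass from $Y/2$ to $Y$ with additional error $\kappa\delta$.

Suppose $\Pi_{Y/2}(x^0)\le\OPT_{Y/2}+\epsilon_0$, and let $x^*$ minimize $\Pi_Y$. By (C2),
\[\|x^0\|_S+\tfrac Y2\|\dv x^0\|_1\le2,\qquad\|x^*\|_S+Y\|\dv x^*\|_1\le1.\]
Decompose $x^*-x^0=p+z$. Then $p$ is small and $\|p\|_S\le3$. The point $x^0+z\in\cB$ has the same divergence as $x^0$, so $\ip cz\ge-\epsilon_0$. Hence $x=x^0+p=x^*-z$ lies in $\cB$ and has $\Pi_Y(x)\le\OPT_Y+\epsilon_0$.

Apply Lemma~\ref{lm:scale} with $h^0=h^1=0$. For all $\|h\|_\infty\le Y$ we get $L(\bar x,h)-\delta\|h\|_F\le\OPT_Y+\epsilon_0+4\delta$. By the minimax theorem, some $g$ with $|g|\le\delta F$ satisfies
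\[\ip c{\bar x}+Y\|\dv(\bar x+g)\|_1\le\OPT_Y+\epsilon_0+4\delta.\]
Lemma~\ref{lm:route} finds such a $g$ with $|g|\le\theta F$, where $\theta=\kappa\delta$. The point $x'=(1-\theta)(\bar x+g)$ equals $(1-\theta)\bar x+\theta g'$ with $|g'|\le F$. By (C1), $x'\in\cB$ and $\Pi_Y(x')\le\OPT_Y+\epsilon_0+4\delta+2\theta$.

We stop when $Y\ge2/(\delta\min_eF_e)$, so that $\|\dv x'\|_1\le\delta\min_eF_e$. Round $x'$ towards zero to a negligibly fine grid, and cancel its divergence exactly along a BFS tree. This adds a flow $g$ with $|g|\le\delta F$, and one more multiplication by $1-\delta$ gives $\tilde x$.
\end{proof}

\begin{lemma}\label{lm:dual}
Given $\tilde x$, with $O(\log n)$ calls to Lemmas~\ref{lm:flatten} and~\ref{lm:scale} we can find $h$ with $\Dual(h)\ge\OPT-\kappa\delta$.
\end{lemma}
\begin{proof}
We maintain a potential $h$ such that some unknown $h^1$ with $\|h^1-h\|_\infty\le Y/6$ has $\Dual(h^1)\ge\OPT-\epsilon_0$. By~\eqref{eq:basic}, $h=0$ works with $\epsilon_0=0$ for some $Y=\poly(n)$. Once $Y$ is negligible, we output $h$. We show how to halve $Y$ with additional error $\kappa\delta$.

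By~\eqref{eq:basic}, $\|h^1\|_F\le3$. Lemma~\ref{lm:flatten}, with $Y/6$ in place of $Y$, gives $h^0$ with $\|h^1-h^0\|_\infty\le Y$ and $\|h^0\|_F\le6\alpha$. Apply Lemma~\ref{lm:scale} with $x^0=\tilde x$, noting that $\|\tilde x\|_S\le2$. Whenever $x\in\cB$ and $x-\tilde x$ is small,
\[\OPT-\epsilon_0\le L(\bar x,h^1)\le L(x,\bar h)+\delta(\kappa+\|x\|_S).\]
Let $h'=(1-\delta)\bar h$. As $L(x,h')=(1-\delta)L(x,\bar h)+\delta\ip cx$, condition (C2) cancels the term $\delta\|x\|_S$. So for these $x$ we have $L(x,h')\ge\ip c{\tilde x}-\epsilon_1$, where $\epsilon_1=\epsilon_0+\kappa\delta\le1$.

Now take any $x\in\cB$ and decompose $x-\tilde x=p+z$. Since $\tilde x+z$ is a feasible circulation, its cost is at least $\OPT$. Let $t=\max\{1,\|\dv x\|_1/2X\}$. Then $p/t$ is small, so linearity gives $L(p,h')\ge-t\epsilon_1$. Therefore
\[L(x,h')=\ip c{\tilde x+z}+L(p,h')\ge\OPT-\epsilon_1-\tfrac Y{12}\|\dv x\|_1.\]
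By the minimax theorem, some potential within $\ell_\infty$-distance $Y/12$ of $h'$ has dual value at least $\OPT-\epsilon_1$.
\end{proof}

Taking $\delta=\epsilon/\kappa$ in Lemmas~\ref{lm:primal} and~\ref{lm:dual} proves Theorem~\ref{thm:solver}, since $\sqrt n+D=O(n^{2/3}D^{1/3})$.

\section{Solving a Single Scale}\label{sec:scale}

In this section, we prove Lemma~\ref{lm:scale}. Set $\ell=\lceil n^{1/3}D^{2/3}\rceil$ and $k=\lceil n/\ell\rceil$.

\paragraph{Local and Global Variables}
We start with the representation of potentials. For a path $P$, let $S(P)$ be its length under $S$.

\begin{lemma}\label{lm:basis}
In $\kappa(k+D)$ rounds we can construct, with high probability, at most $\kappa k$ functions $\psi_a\colon V\to\R_{\ge0}$ and numbers $\rho_v\in[Y/n,3Y]$ with the following properties. Node $v$ knows the list of indices $a$, the values $\psi_a(v)$, and $\rho_v$.
\begin{enumerate}[(i)]
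\item $\sum_a|\nabla\psi_a(e)|\le\kappa S_e$ for all $e$, and $\sum_a\psi_a(v)\le2Y$ for all $v$.
\item Every simple path $P$ has $\sum_{v\in P}\rho_v\le\kappa\ell\,(Y+S(P))$.
\item Every $h$ with $\|h\|_\infty\le Y$ can be written as $h=y+\sum_a\zeta_a\psi_a$, where
\[\|\zeta\|_1\le\kappa k(1+\|h\|_F),\qquad\sum_vy_v^2/\rho_v\le\kappa nY(1+\|h\|_F).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta_i=2^{-i}Y$ for $0\le i\le I$, where $I=O(\log n)$ is such that $2\Delta_I$ is less than every $\ell_\infty$-distance between two points of $\Phi$. For $\theta$ uniform in $[0,1)$, round all coordinates with the same shift:
\[R_i(v)=\lfloor\Phi_v/\Delta_i+\theta\mathbf 1\rfloor.\]
For a pair $a=(i,x)$ with $x$ an integer vector, let $\phi_a(v)=\Pr[R_i(v)=x]$ and $\Delta_a=\Delta_i$. These are the hat functions of the Freudenthal triangulation. We keep only pairs with $\phi_a\ne0$. Each vertex lies in at most $q+1$ supports per level, and $\Pr[R_i(v)\ne R_i(w)]\le S_e/\Delta_i$ for $e=(v,w)$.

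Every vertex broadcasts $\Phi_v$ with probability $\Theta(\log n/\ell)$. By Chernoff bounds, counting sampled vertices lets all nodes agree on a set of \emph{global} pairs, each with support of size at least $\ell/4$, such that all other, \emph{local}, pairs have support of size at most $\ell$. There are at most $\kappa k$ global pairs. Define
\[\psi_a=\Delta_a\phi_a\quad(a\text{ global}),\qquad\rho_v=Y/n+\sum_{a\text{ local}}\Delta_a\phi_a(v).\]
Property (i) follows by summing over the levels. For (ii), fix $i$. In expectation $R_i$ takes at most $1+S(P)/\Delta_i$ values on $P$, and at most $\ell$ vertices are rounded to any local pair. So level $i$ contributes at most $\ell(\Delta_i+S(P))$.

For (iii), take $\mu$ from (C3). Let $N(i,x)=\{v:\|\Phi_v/\Delta_i-x\|_\infty\le1\}$, which contains the support of $\phi_{(i,x)}$. Let $h_a$ be the value of $h$ at a vertex minimizing $\mu$ on $N(a)$. For $i\ge1$, the \emph{parent} of $a=(i,x)$ is the random pair $a'=(i-1,\lfloor(x+b\mathbf 1)/2\rfloor)$, where $b$ is a fair bit. We have $N(a)\subseteq N(a')$. Moreover, the parent of $(i,R_i(v))$ is distributed as $(i-1,R_{i-1}(v))$, because $(\theta+b)/2$ is uniform in $[0,1)$.

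Put $\beta_a=h_a-\E h_{a'}$ for $i\ge1$, and $\beta_a=h_a$ for $i=0$. The sum $\sum_a\beta_a\phi_a(v)$ telescopes to $\E h_{(I,R_I(v))}=h_v$. The set $N(a')$ has diameter at most $4\Delta_a$ and contains $N(a)$. So (C3) gives
\[|\beta_a|\le\min\{2Y,\ 8\Delta_a(1+\mu_v)\}\qquad\text{for all }v\in N(a),\]
and this also holds at level $0$. For global $a$, set $\zeta_a=\beta_a/\Delta_a$. Averaging the bound over the support of $\phi_a$ gives $\|\zeta\|_1\le\frac\kappa\ell\sum_v(1+\mu_v)$. Set $y=\sum_{a\text{ local}}\beta_a\phi_a$. Then $|y_v|\le2(I+1)Y$ and $|y_v|\le8\rho_v(1+\mu_v)$, so $y_v^2/\rho_v\le\kappa Y(1+\mu_v)$. Finally, $\sum_v(1+\mu_v)\le qn(1+\|h\|_F)$.
\end{proof}

\paragraph{The Game}
We describe the change of flow by nonnegative variables $z_j\le\bar u_j$, each with a cost $\tilde c_j$ and a vector $b_j\in\R^V$.
\begin{itemize}
\item An arc $e$ has one variable that raises its flow and one that lowers it. They have $b_j=\pm\dv\mathbf 1_e$ and $\tilde c_j=\pm(c-\nabla h^0)_e$, and $\bar u_j$ is the residual capacity at $x^0$. Variables with $\bar u_j=0$ are dropped.
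\item A vertex $v$ has two slack variables, with $b_j=\pm\mathbf 1_v$, $\tilde c_j=Y$, and $\bar u_j=2X$.
\end{itemize}
Write $v\in j$ if $b_j(v)\neq0$. The \emph{load} of $v$ is $\sum_{j\ni v}z_j$. Let $x(z)\in\cB$ be $x^0$ changed by the arc variables, and put
\[r(z)=\dv x^0+\sum_jz_jb_j,\qquad\cL(z,h)=\ip{\tilde c}z-\ip h{r(z)}.\]
Since slack costs $Y$ per unit,
\begin{equation}\label{eq:slack}
\cL(z,h)\ge L(x(z),h^0+h)-L(x^0,h^0)\qquad\text{if }\|h\|_\infty\le Y.
\end{equation}

Define $A_{aj}=\ip{\psi_a}{b_j}$ and $\sigma_j=\sum_a|A_{aj}|+\frac1\ell\sum_{v\in j}\rho_v$. A \emph{comparator} is a vector $0\le z^*\le\bar u$ with all loads at most $4X$. Every $x\in\cB$ with $x-x^0$ small yields two comparators with $x(z^*)=x$. The first uses no slack, and the second uses slack to make $r(z^*)=0$. For all $h$, they satisfy respectively
\begin{equation}\label{eq:comp}
\cL(z^*,h)+L(x^0,h^0)=L(x,h^0+h)\quad\text{and}\quad\cL(z^*,h)+L(x^0,h^0)=L(x,h^0)+Y\|\dv x\|_1.
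\end{equation}
The total slack is at most $3X$. Lemma~\ref{lm:basis}(i), Lemma~\ref{lm:basis}(ii) applied to each path, and $XY=10$ show that both satisfy
\begin{equation}\label{eq:mass}
\ip\sigma{z^*}\le\kappa(1+\|x-x^0\|_S).
\end{equation}

Let $\kl(a,b)=a\ln(a/b)-a+b$. This function is jointly convex, and
\begin{equation}\label{eq:kl}
\kl(a,b)\ge\frac{(a-b)^2}{2(a+b)},\qquad\kl(a,b)\ge\frac b2-a.
\end{equation}
Put $\KL_\sigma(z,z')=\sum_j\sigma_j\kl(z_j,z'_j)$ and $\KL_a(z,z')=\sum_j|A_{aj}|\kl(z_j,z'_j)$. Note that $\sum_a\KL_a\le\KL_\sigma$.

\paragraph{Steps with Bounded Load}
The next subroutine keeps the iterates' loads small. This is what makes our bound independent of the degrees.

\begin{lemma}\label{lm:cap}
Let $m'$ be the number of variables. Let $G(z)=\sum_jG_j(z_j)$, where each $G_j$ is strictly convex and differentiable on $(0,\infty)$, with $G'_j(0^+)=-\infty$ and $G'_j(X/m')\ge-\poly(n)$. In $O(\log^2n)$ rounds we can find $0<z\le\bar u$, with loads at most $33X$, such that $\ip{\nabla G(z)}{z-z^*}$ is at most a negligible amount for every comparator $z^*$.
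\end{lemma}
\begin{proof}
Let $z_j(\xi)$ minimize $G_j(z_j)+\xi z_j$ on $[0,\bar u_j]$. It is positive, continuous, and nonincreasing in the price $\xi$. Start from $z=z(\xi)$, with $\xi=\poly(n)$ so large that all $z_j\le X/m'$. Halve $\xi$ until it is negligible, and after each halving repeat the following $O(\log n)$ times. Every unfrozen variable is set to $\min\{z_j(\xi),2z_j+X/m'\}$. Then every vertex whose load has just reached $16X$ freezes its variables and records $\xi_v=\xi$. Vertices that never do so have $\xi_v=0$.

Loads stay at most $33X$, and after the repetitions every unfrozen variable equals $z_j(\xi)$. So in the end $z_j=z_j(\xi_j)$, where $\xi_j$ is negligible if $j$ is unfrozen, and $\max_{v\in j}\xi_v\le\xi_j\le2\max_{v\in j}\xi_v$ otherwise. Optimality of $z_j(\xi_j)$ gives $G'_j(z_j)(z_j-z_j^*)\le\xi_j(z^*_j-z_j)$. The frozen variables contribute at most $2\sum_v\xi_v\cdot4X-\frac12\sum_v\xi_v\cdot16X=0$ to the sum of the right-hand sides.
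\end{proof}

\paragraph{Algorithm}
Let $\tau=\kappa/\delta$ be a sufficiently large integer, and set
\[\Lambda=100\tau,\quad\gamma=\frac1{28\Lambda},\quad\bar\eta=\frac1{56k\Lambda^2},\quad N=\frac\tau{\bar\eta},\quad B=\big\lceil26\bar\eta\sqrt{n\ell}\,\big\rceil,\quad\eta=\frac{\bar\eta}B.\]
Algorithm~\ref{alg:scale} runs $N$ \emph{blocks} of $B$ steps. Steps are numbered $t=1,\dots,NB$ across blocks, and $r_t=r(z_t)$. It starts from $z_0=\bar u/\poly(n)$, scaled so that $\ip\sigma{z_0}\le1$ and all loads are at most $X$.

For each index $a$, all nodes keep the same three numbers: a score $s_a$, its quadratic variation $\nu_a$, and a clock $\theta_a$. There is also a snapshot $\hat z_a$, whose entries are stored with the corresponding variables. All nodes know $\hat r_a=\ip{\psi_a}{r(\hat z_a)}$. Each step has \emph{$a$-weight} $Q_a/B$, and the steps between two refreshes of $\hat z_a$ have total $a$-weight exactly $1$.

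\begin{algorithm}[ht]
\caption{\textsc{SolveScale}$(x^0,h^0,Y,\delta)$}\label{alg:scale}
For all $a$, set $s_a=\nu_a=\theta_a=0$ and $\hat z_a=z_0$, and broadcast $\hat r_a$.\\
\For{each of $N$ blocks}{
For all $a$, set $s'_a=s_a-k\bar\eta\,\hat r_a$, $\ \zeta_a=\sinh s'_a$, and $\omega_a=\cosh s'_a+e^{\nu_a}$.\\
For all $a$, set $Q_a=\bar\eta\omega_a$ if $\theta_a+\bar\eta\omega_a<\frac12$, and $Q_a=1-\theta_a$ otherwise.\\
\For{each of the $B$ steps $t$ of the block}{
$y_t(v)=-nY\rho_v\,\eta\big(r_{t-1}(v)+\sum_{1\le i<t}r_i(v)\big)$ and $h_t=y_t+\sum_a\zeta_a\psi_a$.\\
Get $z_t$ from Lemma~\ref{lm:cap} for $G(z)=\eta\cL(z,h_t)+\KL_\sigma(z,z_{t-1})+\sum_a\frac{Q_a}B\KL_a(z,\hat z_a)$.
}
Let $\bar z$ be the average iterate of the block. Sample at most one pair $(a,j)$, each with probability $\frac{k\bar\eta}\gamma|A_{aj}|(\bar z_j+\hat z_{a,j})$.\label{line:sample}\\
Broadcast $a$ and $m_a=-\gamma\operatorname{sign}(A_{aj})\frac{\bar z_j-\hat z_{a,j}}{\bar z_j+\hat z_{a,j}}$. All unsampled indices have $m_a=0$.\\
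For all $a$, set $s_a=s'_a+m_a$, add $m_a^2$ to $\nu_a$, and add $Q_a$ to $\theta_a$.\\
\For{each $a$ with $\theta_a=1$}{
Refresh $\hat z_a$ to the $a$-weighted average of the iterates since its last refresh. Set $\theta_a=0$ and broadcast the new $\hat r_a$.
}
}
\Return $\bar x=x\big(\frac1{NB}\sum_tz_t\big)$ and $\bar h=h^0+\frac1{NB}\sum_th_t$.
\end{algorithm}

Let $\Theta=\frac1k\sum_a(\cosh s_a+e^{\nu_a})$, which is initially at most $\kappa$. We will prove the invariants
\begin{equation}\label{eq:inv}
\Theta\le\Lambda\ \text{ and }\ \sum_{a,j}|A_{aj}|\hat z_{a,j}\le\Lambda\ \text{ between blocks,}\qquad\ip\sigma{z_t}\le\Lambda\ \text{ for all }t.
\end{equation}
For the analysis, stop the algorithm at the first violation. Lemma~\ref{lm:basis}(i) gives
\begin{equation}\label{eq:res}
|\ip{\psi_a}{r(z)}|\le20+\sum_j|A_{aj}|z_j.
\end{equation}
So before a violation, $|s'_a-s_a|\le1$ and $\|\zeta\|_1\le\sum_a\omega_a\le3k\Lambda$. Hence $\bar\eta\omega_a\le\frac12$, which implies $Q_a\ge\bar\eta\omega_a$. The probabilities in line~\ref{line:sample} sum to at most $2k\bar\eta\Lambda/\gamma=1$. Also, $h_t$ is polynomially bounded, so Lemma~\ref{lm:cap} applies.

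For a comparator $z^*$ and $\|h^*\|_\infty\le Y$, define $\mathrm{Gap}_t=\eta\sum_{i=1}^t\big(\cL(z_i,h^*)-\cL(z^*,h_i)\big)$.

\begin{lemma}\label{lm:regret}
With high probability, \eqref{eq:inv} is never violated, and at the end of every block
\begin{equation}\label{eq:master}
\mathrm{Gap}_t+\KL_\sigma(z^*,z_t)+\tfrac12\sum_a\KL_a(z^*,\hat z_a)+\Theta\le\kappa\big(1+\ip\sigma{z^*}+\|h^*\|_F\big)
\end{equation}
for all comparators $z^*$ and all $\|h^*\|_\infty\le Y$ simultaneously.
\end{lemma}
\begin{proof}
Write $h^*=y^*+\sum_a\zeta^*_a\psi_a$ as in Lemma~\ref{lm:basis}(iii). Since $\cL(z_i,h^*)-\cL(z_i,h_i)=\ip{h_i-h^*}{r_i}$, the quantity $\mathrm{Gap}_t$ is the sum of the left-hand sides of \eqref{eq:flowreg}, \eqref{eq:localreg}, and \eqref{eq:globalreg} below.

\emph{Flow variables.} Use Lemma~\ref{lm:cap} and the identity $(z-z^*)\ln(z/w)=\kl(z^*,z)+\kl(z,w)-\kl(z^*,w)$. They show that $\eta(\cL(z_i,h_i)-\cL(z^*,h_i))$ is at most
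\[\KL_\sigma(z^*,z_{i-1})-\KL_\sigma(z^*,z_i)-\KL_\sigma(z_i,z_{i-1})+\sum_a\frac{Q_a}B\Big(\KL_a(z^*,\hat z_a)-\KL_a(z^*,z_i)-\KL_a(z_i,\hat z_a)\Big).\]
By convexity, the $a$-weighted sum of $\KL_a(z^*,z_i)$ between two refreshes is at least the divergence from $z^*$ to the new snapshot. So the snapshot terms telescope. Applying convexity within each block as well, we get
\begin{align}
\eta\sum_{i\le t}\big(\cL(z_i,h_i)-\cL(z^*,h_i)\big)\le{}&2\KL_\sigma(z^*,z_0)-\KL_\sigma(z^*,z_t)-\sum_a(1-\theta_a)\KL_a(z^*,\hat z_a)\notag\\
&-\sum_{i\le t}\KL_\sigma(z_i,z_{i-1})-\sum_{\text{blocks}}\sum_aQ_a\KL_a(\bar z,\hat z_a).\label{eq:flowreg}
\end{align}
The last sum is over completed blocks, with the snapshots used in them. Inequality~\eqref{eq:flowreg} also holds inside a block, if $\theta_a\le1$ denotes the $a$-weight since the last refresh. Between blocks, $\theta_a<\frac12$. By the choice of $z_0$, we have $\KL_\sigma(z^*,z_0)\le1+O(\log n)\ip\sigma{z^*}$.

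\emph{Local variables.} Let $\Psi(U)=\frac{nY}2\sum_v\rho_vU_v^2$ and $U_t=\eta\sum_{i=1}^tr_i$. Then $y_t=-\nabla\Psi(U_{t-1}+\eta r_{t-1})$. Expanding $\Psi$ around this point gives
\[\Psi(U_t)-\Psi(U_{t-1})\le-\eta\ip{y_t}{r_t}+\eta^2\Psi(r_t-r_{t-1}).\]
Loads are at most $33X$, so Cauchy--Schwarz and~\eqref{eq:kl} give $(r_t(v)-r_{t-1}(v))^2\le132X\sum_{j\ni v}\kl(z_{t,j},z_{t-1,j})$. By the definition of $\sigma$,
\[\eta^2\Psi(r_t-r_{t-1})\le66\,\eta^2n\ell\,XY\,\KL_\sigma(z_t,z_{t-1})\le\KL_\sigma(z_t,z_{t-1}).\]
Finally, $-\ip{y^*}{U_t}\le\Psi(U_t)+\frac1{2nY}\sum_v(y^*_v)^2/\rho_v$. Hence, for every $t$,
\begin{equation}\label{eq:localreg}
\eta\sum_{i\le t}\ip{y_i-y^*}{r_i}\le\kappa(1+\|h^*\|_F)+\sum_{i\le t}\KL_\sigma(z_i,z_{i-1}).
\end{equation}

\emph{Global variables.} Fix a block, and condition on everything before line~\ref{line:sample}. By~\eqref{eq:kl},
\[\E m_a=-k\bar\eta\ip{\psi_a}{r(\bar z)-r(\hat z_a)},\qquad\E m_a^2\le2\gamma k\bar\eta\,\KL_a(\bar z,\hat z_a).\]
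So $s_a$ changes by $-k\bar\eta\ip{\psi_a}{r(\bar z)}+(m_a-\E m_a)$. Expand $\cosh$ around $s'_a$, using convexity at the old score and $|m_a|\le\frac12$ at the new one. This shows that $\Theta$ increases by at most
\[-\bar\eta\sum_a\zeta_a\ip{\psi_a}{r(\bar z)}+\frac1k\sum_a\Big(\zeta_a(m_a-\E m_a)+2\omega_am_a^2\Big).\]
Let $Z$ be the sum, over completed blocks, of the second term minus $\sum_aQ_a\KL_a(\bar z,\hat z_a)$.

We claim that $e^Z$ is a supermartingale. Put
\[\xi=\frac1k\sum_a(\zeta_am_a+2\omega_am_a^2),\qquad\mathcal V=\frac1k\sum_a\omega_a\E m_a^2\le2\gamma\sum_aQ_a\KL_a(\bar z,\hat z_a).\]
The increment of $Z$ is at most $\xi-\E\xi+2\mathcal V-\mathcal V/2\gamma$. At most one $m_a$ is nonzero, and for it $|\xi|\le2\omega_a|m_a|/k\le6\Lambda\gamma\le1$. Thus $\E\xi^2\le12\Lambda\mathcal V$ and $\E e^\xi\le\exp(\E\xi+12\Lambda\mathcal V)$. As $1/2\gamma=14\Lambda$, the claim follows.

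Let $M_a$ be the sum of $m_a-\E m_a$ over completed blocks. Since $e^{x-x^2}\le1+x$ for $|x|\le\frac12$, the processes $e^{\pm M_a-\nu_a}$ are supermartingales too. By the maximal inequality for nonnegative supermartingales, with high probability $Z\le O(\log n)$ and all $|M_a|\le\nu_a+O(\log n)$ throughout. This event does not involve $z^*$ or $h^*$, and we assume it from now on.

If $\Theta\le\Lambda$ at the start of a block, then $|s_a|$ and $\nu_a$ are $O(\log n)$ at its end. So $|\eta\sum_{i\le t}\ip{\psi_a}{r_i}|=|s_a-M_a|/k=O(\log n)/k$. Writing $\zeta^{(i)}$ for the coefficients used in step $i$, we obtain at the end of a block
\begin{equation}\label{eq:globalreg}
\eta\sum_{i\le t}\sum_a(\zeta^{(i)}_a-\zeta_a^*)\ip{\psi_a}{r_i}\le\kappa(1+\|h^*\|_F)-\Theta+\sum_{\text{blocks}}\sum_aQ_a\KL_a(\bar z,\hat z_a).
\end{equation}
Adding \eqref{eq:flowreg}, \eqref{eq:localreg}, and \eqref{eq:globalreg} gives~\eqref{eq:master} for every block completed before the algorithm is stopped.

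\emph{Invariants.} Take $h^*=h^1-h^0$, and let $z^*$ be the second comparator of $x=x^0$. Then $\cL(z^*,h)\le10$ for all $h$, and $\cL(z_i,h^*)\ge-10$ by~\eqref{eq:slack}. So $\mathrm{Gap}_t\ge-20\tau$, and the right-hand side of~\eqref{eq:master} is at most $\kappa$. With~\eqref{eq:kl}, we get $\Theta\le20\tau+\kappa$ and $\sum_{a,j}|A_{aj}|\hat z_{a,j}\le80\tau+\kappa$ at the end of a block. Both are at most $\Lambda$.

For the third invariant, let $t$ maximize $\ip\sigma{z_t}$ within the next block. Use \eqref{eq:flowreg} and~\eqref{eq:localreg} up to step $t$, and~\eqref{eq:globalreg} up to the start of the block. By~\eqref{eq:res}, the missing global terms sum to at most
\[\bar\eta\big(\|\zeta\|_1+\|\zeta^*\|_1\big)\big(20+\ip\sigma{z_t}\big)\le\tfrac14\big(20+\ip\sigma{z_t}\big).\]
Therefore $\frac12\ip\sigma{z_t}-\kappa\le\KL_\sigma(z^*,z_t)\le20\tau+\kappa+\frac14\ip\sigma{z_t}$, which gives $\ip\sigma{z_t}\le80\tau+\kappa\le\Lambda$. By induction over the blocks, no violation occurs.
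\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:scale}]
Apply~\eqref{eq:master} at the last step, with $h^*=h-h^0$ and each of the two comparators of $x$. Divide by $\eta NB=\tau$. Since $\cL$ is affine in each argument, \eqref{eq:slack}, \eqref{eq:comp}, and~\eqref{eq:mass} give the claimed inequality.

In a step, neighbors exchange $h_t$ and run Lemma~\ref{lm:cap}, which takes $O(\log^2n)$ rounds. There are $NB\le N+26\tau\sqrt{n\ell}$ steps. To sample a pair, we sum the probabilities up a BFS tree and walk down it, in $O(D)$ rounds. A refresh is one sum over the tree and also takes $O(D)$ rounds. Between two refreshes of $a$, the values $\bar\eta\omega_a$ sum to at least $\frac12$. So there are at most $6k\Lambda\tau\le N$ refreshes. The initial values $\hat r_a$ are pipelined in $O(\kappa k+D)$ rounds. As $N=n^{o(1)}k$, the total is $n^{o(1)}(\sqrt{n\ell}+kD)=n^{2/3+o(1)}D^{1/3}$.
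\end{proof}

\section{Refining a Chart}\label{sec:refine}

In this section, we return to the unnormalized instance. We assume that $u\ge1$ and that $u/2$ is a circulation; Appendix~\ref{app:flow} arranges this.

\begin{theorem}\label{thm:refine}
There is $q_0=\alpha\log^{O(1)}n$ with the following property. Given a polynomially bounded chart of width $W>1$ and quality $n^{o(1)}$, we can compute a chart of width at most $W/2$ and quality $q_0$ in $n^{2/3+o(1)}D^{1/3}$ rounds, with high probability. Its polynomial bounds depend only on the instance and on an upper bound on $W$.
\end{theorem}

Let $b_0=\Theta(\log n)$ be sufficiently large, and set
\[\epsilon=\frac1{8b_0},\qquad K=\frac{18}\epsilon,\qquad W'=\frac W{4K}.\]

\paragraph{Charts from Witnesses}
A \emph{witness} consists of flows $0\le f^\pm\le u$ and potentials $h^\pm$, such that $\frac12(f^++f^-)$ is a circulation of cost at most $\OPT+3W'$, and $\Dual(h^\pm)\ge\OPT-3W'$. For an arc $e$, a flow value $f\in[0,u_e]$, and a reduced cost $s$, let
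\[\Gamma_e(f,s)=f\max\{s,0\}+(u_e-f)\max\{-s,0\}.\]
This is nonnegative, affine in $f$, and convex in $s$. Its sum over all arcs is $\Gamma(f,s)=\max_{0\le f'\le u}\ip s{f-f'}$. For a feasible circulation $f$, the value $\Gamma(f,c-\nabla h)$ is the gap of $f$ and $h$.

\begin{lemma}\label{lm:average}
Given $J$ witnesses, let $f^\circ$ and $h^\circ$ be the averages of their $2J$ flows and $2J$ potentials, and let
\[F=\frac1{2J}\sum_{j=1}^J|f^{j,+}-f^{j,-}|,\qquad\Phi_v=\frac1{2J}\big(h_v^{j,+}-h_v^{j,-}\big)_{j=1}^J.\]
Then (C1) and (C2) hold with width $24W'$.
\end{lemma}
\begin{proof}
Let $|g|\le F$ and $|\xi|\le S$. On each arc, $f^\circ+g$ is a convex combination of the $2J$ flow values with coefficients at most $1/J$. In particular, $g\in\cB$. The same holds for $c-\nabla h^\circ+\xi$ and the $2J$ reduced costs. Hence
\[\Gamma(f^\circ+g,\ c-\nabla h^\circ+\xi)\le\frac1{J^2}\sum_{j,\pm}\sum_{j',\pm}\Gamma(f^{j,\pm},c-\nabla h^{j',\pm})\le4\cdot6W',\]
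where we averaged the two flows of each witness. In the maximum that defines $\Gamma$, take $f'=f^\circ$ with $\xi=0$ to get (C1). Take $f'=f^\circ+x$ with $g=0$ and $\xi=-S\operatorname{sign}(x)$ to get (C2).
\end{proof}

Our first witness keeps $F$ positive and $\Phi$ injective. Compute $f,h$ with gap at most $W'$, and let
\[f^+=(1-\theta)f+\theta u,\qquad f^-=(1-\theta)f,\qquad h_v^\pm=h_v\pm\theta\cdot\mathrm{ID}(v).\]
This is a witness for some $\theta=1/\poly(n)$ that depends only on the instance. The other witnesses serve to establish (C3).

\paragraph{Probes}
A probe is specified by a scale $\Delta$, signs $\chi\in\{\pm1\}^V$, and weights $d_v\ge W'/(n\Delta)$ of total $d(V)=2W'/\Delta$. Take two copies of the instance, on vertices $(v,+1)$ and $(v,-1)$. For every $v$, add
\begin{itemize}
\item a \emph{reward arc} from $(v,\chi_v)$ to $(v,-\chi_v)$, of cost $-\Delta$ and capacity $d_v$;
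\item two opposite \emph{toll arcs} between the copies of $v$, of cost $K\Delta$ and capacity $2t+d_v$, where $t=W/(nK\Delta)$.
\end{itemize}

The old chart extends to this instance. Use it on both copies, and append to $\Phi$ a coordinate equal to $\pm K\Delta/2$ on copy $\pm1$. Put flow $t$ on the toll arcs, and a further $d_v/2$ around the reward arc and the opposite toll arc. Set $F=t$ on toll arcs and $F=d_v/2$ on reward arcs. A new arc adds at most $u_e(|c_e|+S_e)$ to the width, so (C1) and (C2) hold with width $13W$. For (C3), take the vectors $\mu^\pm$ of the two copies, and use $\mu^+_v+\mu^-_v+|h_v^+-h_v^-|/(K\Delta)$ on both copies of $v$. By the choice of $t$, the quality is $O(q)$.

So Theorem~\ref{thm:solver} solves the probe up to gap $\epsilon W'/4$. Let $f^\pm$ and $h^\pm$ be the solution on the two copies. Call $v$ \emph{pinned} if $\chi_v(h_v^+-h_v^-)\ge\Delta/2$. The probe \emph{fails} if the unpinned vertices have weight more than $\epsilon d(V)$.

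\begin{lemma}\label{lm:probe}
The solution $(f^\pm,h^\pm)$ is a witness. If the probe fails, then the decomposition of $g=\frac12(f^+-f^-)$ contains paths of total value at least $\epsilon d(V)/4$, each joining vertices of opposite sign, such that the paths with endpoint $v$ have total value at most $d_v$.
\end{lemma}
\begin{proof}
For any feasible circulation of the probe, the average of the two copies is a feasible circulation of the original instance. Rewards total at most $2W'$. So the optimum of the probe lies in $[2\OPT-2W',\,2\OPT]$. Our solution therefore satisfies
\[\ip c{f^++f^-}+(\text{tolls paid})\le2\OPT+3W',\qquad\Dual(h^+)+\Dual(h^-)\ge2\OPT-3W',\]
because the new arcs contribute nonpositive terms to the dual value. As $\Dual(h^\pm)\le\OPT$, we have a witness. Moreover, the total flow on toll arcs is at most $3W'/(K\Delta)=\epsilon d(V)/12$.

Let $a_v$ be the flow on the reward arc of $v$. If $v$ is unpinned, this arc has reduced cost below $-\Delta/2$, so it contributes at least $(d_v-a_v)\Delta/2$ to the gap. Hence a failing probe has $\sum_va_v\ge\frac34\epsilon d(V)$. We have $\dv g(v)=\chi_va_v+e_v$, where $e$ comes from the toll arcs and $\|e\|_1\le\epsilon d(V)/12$. Decompose $g$, and at each $v$ discard paths of value at most $|e_v|$, so that the remaining paths with endpoint $v$ have value at most $a_v$ and the direction prescribed by $\chi_v$. The value that remains is at least $\frac12\sum_va_v-\frac32\|e\|_1\ge\epsilon d(V)/4$.
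\end{proof}

\paragraph{Choosing the Signs}
The signs come from a partition into well-connected \emph{cells}.

\begin{lemma}\label{lm:cells}
Given polynomially bounded capacities $\hat F$ and weights $d$, and $\beta\in(0,1)$, in $n^{o(1)}(\sqrt n+D)$ rounds we can implicitly compute a partition of $V$ into cells such that:
\begin{enumerate}[(i)]
\item the edges between different cells have total capacity at most $\beta d(V)$;
\item for every $h$ there is $\tilde h$, constant on cells, with $\sum_vd_v|h_v-\tilde h_v|\le O(\alpha\log^2n/\beta)\|h\|_{\hat F}$.
\end{enumerate}
We also obtain $b_0$ sign vectors that are constant on cells. With high probability, every two cells differ in one of them.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:GKK}(b) and let $\varphi=\beta/\Theta(\log^2n)$. For each tree and each integer $i$, consider the \emph{class} of edges with $2^i\le\capa(t)<2^{i+1}$, and put $\lambda(t)=\lfloor\varphi\,d(V_t)/2^i\rfloor$. Select $t$ if $\lambda(t)\ge1$ and every edge of its class below it has smaller $\lambda$. This is decided by a convergecast of the lexicographic maximum of $(\lambda(t),-|V_t|)$. Two vertices share a cell if they lie in the same selected sets $V_t$.

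At most $2\lambda(t)-1$ selected edges of a class lie at or below a selected edge $t$. This follows by induction, since $\lambda(t)$ is at least the sum of the values of the topmost selected edges below $t$, and larger than each. So a class contributes selected capacity at most $4\varphi d(V)$. There are $O(\log^2n)$ classes, which proves (i).

Let $|b|\le d$ sum to zero on each cell, and hence on each selected set. Any tree edge $t$ has $\lambda(t)=0$, or has a selected edge of its class with the same $\lambda$ at or below it. In both cases $|b(V_t)|\le\capa(t)/\varphi$. So $b$ is routable with congestion $\alpha/\varphi$, which gives $\ip bh\le(\alpha/\varphi)\|h\|_{\hat F}$. If $\tilde h$ is the weighted median of $h$ on each cell, then one such $b$ has $\ip bh=\sum_vd_v|h_v-\tilde h_v|$. This proves (ii).

For a sign vector, every selected edge draws a random bit, and a vertex takes the parity of the bits above it in all trees. Two cells get different signs with probability $\frac12$.
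\end{proof}

\begin{algorithm}[ht]
\caption{\textsc{Separate}$(\Delta,d)$}
Set $\hat F=\theta u$.\\
\While{true}{
Apply Lemma~\ref{lm:cells} with $\beta=\epsilon^2/64$.\\
Run a probe for each of the $b_0$ sign vectors, and keep all witnesses.\\
\lIf{no probe fails}{\Return}
Add $|g|=\frac12|f^+-f^-|$ of one failing probe to $\hat F$.
}
\end{algorithm}

\begin{lemma}\label{lm:entropy}
\textsc{Separate} returns after $O(\log n/\epsilon)$ iterations.
\end{lemma}
\begin{proof}
Let $M_i(v,w)=M_i(w,v)$ be the value of the paths between $v$ and $w$ that Lemma~\ref{lm:probe} gives for the failing probe of iteration $i$. Define a Markov chain with $\Pr[X_0=v]=d_v/d(V)$, which in step $i$ moves from $v$ to $w$ with probability $M_i(v,w)/2d_v$ and otherwise stays. Every step is reversible with respect to the initial distribution.

Let $\chi$ be the sign vector of the failing probe of iteration $i$. Step $i$ moves with probability at least $\epsilon/4$, and every move changes the sign. Conditioned on $X_i$, the probability of having moved is at most $\frac12$. The binary entropy satisfies $2p\le H_2(p)\le2\sqrt p$ for $p\le\frac12$. Hence $H(\chi(X_{i-1})\mid X_i)\ge\epsilon/2$.

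The paths of all earlier iterations fit together in $\hat F$. By Lemma~\ref{lm:cells}(i), the chain crosses between the current cells before step $i$ with probability at most $\beta$. Hence $H(\chi(X_{i-1})\mid X_0)\le H_2(\beta)\le\epsilon/4$. By the Markov property,
\[I(X_0;X_{i-1})-I(X_0;X_i)=I(X_0;X_{i-1}\mid X_i)\ge I(X_0;\chi(X_{i-1})\mid X_i)\ge\epsilon/4.\]
The mutual information starts at no more than $\log_2n$ and stays nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
Call $v$ \emph{settled} in a call to \textsc{Separate} if it is pinned in all $b_0$ probes of the last iteration. Unsettled vertices have weight at most $d(V)/8$.

Use the scales $\Delta=\theta,2\theta,4\theta,\dots$, up to the first one that is at least $W/\theta$. For each scale, call \textsc{Separate} $T=\lceil7\log_2n\rceil$ times, with
\[d_v=\frac{W'}\Delta\Big(\frac1n+\frac{2^{o_v}}{\sum_w2^{o_w}}\Big),\]
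where $o_v$ counts the earlier calls at this scale in which $v$ was unsettled. Each call multiplies $\sum_w2^{o_w}$ by at most $5/4$. So in the end $o_v\le\log_2n+T\log_2(5/4)<T/2$. Thus, at each scale, any two vertices are settled in a common call.

We have collected $J=\log^{O(1)}n$ witnesses, each with one call to Theorem~\ref{thm:solver}. Lemma~\ref{lm:average} gives (C1) and (C2) with width $24W'\le W/2$. The first witness ensures $F\ge\theta/2J$ and that points of $\Phi$ have distance at least $\theta/J$. Every $\hat F$ that we used is at most $2JF$.

For (C3), fix $h$. For each call, take $\tilde h$ from Lemma~\ref{lm:cells}(ii) for its last partition, and set
\[\mu_v=\frac{4J^2\|h\|_F}W+4J\sum_{\text{calls}}\frac{|h_v-\tilde h_v|}\Delta.\]
As $d_v\ge W'/(n\Delta)$, we have $\sum_v\mu_v\le\alpha\log^{O(1)}n\cdot n\|h\|_F/W'$.

Let $v\neq w$ and $\rho=\|\Phi_v-\Phi_w\|_\infty$. If no scale exceeds $2J\rho$, then $|h_v-h_w|\le2J\|h\|_F/\theta\le\rho\cdot4J^2\|h\|_F/W\le\rho\mu_v$. Otherwise there is a scale with $2J\rho<\Delta\le4J\rho$. Take a call at this scale that settles both vertices. If they were in different cells, some probe would pin them with opposite signs. Its coordinate of $\Phi$ would then give $\rho\ge\Delta/2J$, a contradiction. So $\tilde h_v=\tilde h_w$, and
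\[|h_v-h_w|\le|h_v-\tilde h_v|+|h_w-\tilde h_w|\le\rho(\mu_v+\mu_w).\]

Finally, the gap between a potential $h$ and the circulation $u/2$ is $\frac12\sum_eu_e|c_e-\nabla h_e|$. So witness potentials have polynomially bounded differences. Shifting each by a constant, which affects none of (C1)--(C3), makes the new chart polynomially bounded.
\end{proof}

\appendix
\section{Minimum Cost Flow}\label{app:flow}

In this appendix, we prove Theorem~\ref{thm:flow} and Corollary~\ref{cor}.

\paragraph{Reduction to a Unique Circulation}
Let $M$ bound the absolute costs. To find a minimum cost maximum $s$-$t$ flow, add a path from $t$ to $s$ through virtual vertices, placed along a shortest path of the network. Give it capacity $\sum_eu_e$ and total cost $-(nM+1)$. A minimum cost circulation then restricts to the desired flow.

We isolate an optimum as in~\cite{DS08}. Replace $c_e$ by $Zc_e+r_e$, where $r_e$ is uniform in $\{1,\dots,R\}$ and $Z>R\sum_eu_e$ is an integer. Since the feasible polytope is integral, every new optimum is an old one. As a function of $r_e$, the optimal value is concave with integer slopes in $[0,u_e]$, so it has at most $u_e$ breakpoints. If two optima differ on $e$, then $r_e$ is a breakpoint. So for large $R=\poly(n)$, the optimum $f^*$ is unique, and hence integral, with high probability.

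\paragraph{The First Chart}
Let $A>n\max_e|c_e|$ be an integer. Give every arc an opposite arc of the same capacity and of cost $A$. Compute an Euler tour of a BFS tree in $O(D)$ rounds, and create a virtual vertex $t_i$ for its $i$-th visit. Join $t_i$ to $t_{i+1}$ and to the visited vertex, each time by two opposite arcs of cost $A$.

Call an arc \emph{thick} if it joins consecutive tour vertices, or a vertex and its first visit. The other arcs at tour vertices get capacity $1$. Thick arcs get capacity $U$, the total capacity of all arcs that are not thick. Every simple cycle through a new arc has positive cost, so $f^*$ remains the unique optimum. Also, $u/2$ is now a circulation, and the diameter is still $O(D)$.

Let $f^\circ=F=u/2$ and $h^\circ=0$. Put $\Phi(t_i)=2iA$, and $\Phi(v)=(2i+1)A$ if $v$ is first visited at $t_i$. In both cases we say that the vertex has index $i$. Thick arcs have $S_e\le2A$, and the others have $S_e=O(nA)$. So (C1) and (C2) hold with $W=\sum_eu_e(|c_e|+S_e)=O(nUA)$.

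For (C3), let $a_j$ be the sum of $|\nabla h_e|$ over the thick arcs at $t_j$. Give a vertex of index $i$ the value $\mu=\frac2A\sum_ja_j/(1+|i-j|)$. Two distinct vertices with indices $i\le i'$ are at distance at least $(i'-i+1)A/2$, and their $h$-values differ by at most $a_i+\dots+a_{i'}$. This gives the pointwise inequality. Moreover,
\[\sum_v\mu_v=O(\log n)\frac{\|h\|_F}{UA}=O(\log n)\frac{n\|h\|_F}W.\]
So we have a polynomially bounded chart of quality $O(\log n)$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Apply Theorem~\ref{thm:refine} $O(\log n)$ times, until $W\le1$. Neither the quality nor the polynomial bounds deteriorate. Theorem~\ref{thm:solver} then gives a feasible circulation $f$ of cost at most $\OPT+\frac13$.

The difference $f-f^*$ decomposes into cycles of the residual graph of $f^*$. By uniqueness and integrality of the costs, each has cost at least $1$ per unit of flow. So $\|f-f^*\|_\infty\le\frac13$, and every node obtains $f^*$ by rounding. In total we made $\log^{O(1)}n$ calls to subroutines that take $n^{2/3+o(1)}D^{1/3}$ rounds.
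\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The vertices reachable from $s$ in the residual graph of a maximum flow form a minimum cut. They can be found in $\tilde O(\sqrt nD^{1/4}+D)$ rounds~\cite{GU15}.

For matching, direct the edges from left to right, with capacity $1$ and cost minus their weight. Add a virtual copy of a BFS tree, with arcs of cost $0$ and capacity $n$ in both directions. Add arcs of cost $0$ and capacity $1$ to each left vertex from its copy, and from each right vertex to its copy. An integral minimum cost circulation gives a maximum weight matching.
\end{proof}

\end{document}
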